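\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tO}{\widetilde{\Omega}}

\title{Roth's Theorem with $\varepsilon=0$ for $G$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the continued fraction of an irrational $G$-function has partial quotients of bounded degree. More generally, we remove the $\varepsilon$ from the theorem of Chudnovsky--Chudnovsky and Osgood on rational approximation for every Fuchsian differential equation with rational exponents. The monodromy group and the position of the singular points are arbitrary. We also show that the diagonal Pad\'e approximants of these functions have a bounded number of spurious poles.
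\end{abstract}

\section{Introduction}

This paper concerns three aspects of the approximation of a power series by rational functions: the order of contact, the vanishing of Hankel determinants, and the location of the poles of the Pad\'e approximants.

\subsection{The $\varepsilon=0$ Conjecture}

For $f\in\C((1/z))$, let $\ord f$ denote the order of vanishing of $f$ at infinity. If $f$ is irrational, that is, $f\notin\C(z)$, then it has an infinite continued fraction $[a_0,a_1,\ldots]$ with $a_j\in\C[z]$. The convergents $p_j/q_j$ are the diagonal Pad\'e approximants of $f$, and
\[
\ord(f-p_j/q_j)=2\deg q_j+\deg a_{j+1}.
\]
Every $p/q$ with $\ord(f-p/q)>2\deg q$ is a convergent.

\begin{conjecture}\label{conj}
Let $f\in\C((1/z))$ be an irrational solution of a linear differential equation over $\C(z)$. Then there is a constant $C$ such that
\begin{equation}\label{eq:main}
\ord(f-p/q)\le 2\deg q+C
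\end{equation}
for all $p,q\in\C[z]$ with $q\ne0$. Equivalently, the partial quotients of $f$ have bounded degree.
\end{conjecture}

The problem goes back to the work of Chudnovsky and Chudnovsky \cite{CC}. For algebraic $f$ it is known as the Gonchar--Chudnovsky conjecture; see \cite{AY22} for its history.

\subsection{Approximation Theorems}

Uchiyama \cite{Uch} proved the analogue of Roth's theorem for algebraic series, and Kolchin \cite{Kol} asked for such a theorem for solutions of differential equations. The linear case was settled in the 1980s.

\begin{theorem}[Chudnovsky, Chudnovsky \cite{CC}; Osgood \cite{Os85}]\label{thm:CCO}
Let $f$ be as in Conjecture \ref{conj} and let $\varepsilon>0$. Then $\ord(f-p/q)\le(2+\varepsilon)\deg q+C(f,\varepsilon)$.
\end{theorem}

For algebraic $f$, this also follows from Vojta's $1+\varepsilon$ inequality, proved by Yamanoi \cite{Yam} and McQuillan (see \cite{Gas}, and \cite{Curv} for a recent proof). The bound \eqref{eq:main} is classical for solutions of Riccati equations \cite{Kol,Os73}. The closest earlier result to ours is the following.

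\begin{theorem}[Aptekarev, Yattselev \cite{AY22}]
Conjecture \ref{conj} holds for algebraic functions whose branch points are in general position.
\end{theorem}

Their proof uses the strong asymptotics of \cite{AY15}, which are obtained for singularities of the form $h_1(z)(z-a)^\alpha+h_2(z)$ or $h_1(z)\log(z-a)+h_2(z)$. General position is a condition on the contour $\Delta$ of Theorem \ref{thm:stahl} below. Each branch point on $\Delta$ must be the end of exactly one arc, and the other junctions must be triple. The jump of $f$ is also assumed there not to vanish on the arcs.

We work with the following class of functions.

\begin{definition}
A series $f\in\C((1/z))$, convergent near infinity, is \emph{algebro-logarithmic} if there is a finite set $\Sigma\subset\C$ such that
\begin{enumerate}
\item $f$ continues holomorphically along every path in $\C\setminus\Sigma$;
\item near each $a\in\Sigma$, every branch of $f$ is a polynomial in $\log(z-a)$ whose coefficients are meromorphic germs in $(z-a)^{1/d}$, for some $d\ge1$.
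\end{enumerate}
\end{definition}

Our main result is the following theorem.

\begin{theorem}\label{thm:main}
Every irrational algebro-logarithmic series satisfies \eqref{eq:main}. In particular, Conjecture \ref{conj} holds for all Fuchsian equations with rational exponents.
\end{theorem}

\begin{corollary}\label{cor:G}
Let $\sum_{j\ge0}b_jx^j$ be a $G$-function which is not a rational function. Then $\sum b_jz^{-j-1}$ has partial quotients of bounded degree. Moreover, there is an integer $C$ such that among any $C$ consecutive Hankel determinants $\det(b_{i+j})_{0\le i,j<n}$, at least one is nonzero.
\end{corollary}

The corollary applies, for instance, to polynomials in polylogarithms, to the series ${}_{s+1}F_s$ with rational parameters, and to diagonals of rational functions, all with algebraic coefficients. Algebraic functions are a special case of Theorem \ref{thm:main}, but most of the proof is needed because the monodromy may be infinite. We do not prove Conjecture \ref{conj} for equations with irregular singularities or irrational exponents; see Example \ref{ex:osc}.

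\subsection{Spurious Poles}

Stahl \cite{St97a} showed that the diagonal Pad\'e approximants of a function with finitely many singular points converge in capacity outside $\Delta$. Poles of the approximants which stay away from $\Delta$ can prevent uniform convergence, and he conjectured \cite{St97b} that for an algebraic function their number is bounded. This is known in general position \cite{AY15,AY22}. Our proof gives the same conclusion for the whole class above. Let $g$ be the Green function of the complement of $\Delta$ with pole at infinity.

\begin{theorem}\label{thm:poles}
Let $f$ be irrational and algebro-logarithmic. There is a constant $C$ with the following property. If $r$ is a convergent of $f$ whose denominator has sufficiently large degree $n$, then $r$ has at most $C$ poles, and $f-r$ has at most $C$ zeros, in the set $\{z\in\C: g(z)>(\log n)^{52}/n\}$.
\end{theorem}

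The proofs have two steps. First, we use the maximum principle on the two-sheeted surface attached to $\Delta$, which goes back to Nuttall \cite{Nut}, to estimate $|f-r|$ outside very small discs around the vertices of $\Delta$. Only two branches of $f$ matter along each arc, and the argument principle applies there.

Second, we treat the discs, where infinitely many branches may matter. We construct a plane graph almost all of whose faces contain a pole of $r$, and apply Euler's formula. This is a Riemann--Hurwitz count for moving targets. The length--area method used here comes from Ahlfors' theory of covering surfaces \cite{Ahl}. Yamanoi \cite{Yam} applied that theory to finitely many moving targets, also grouping them according to their mutual distances.

\subsection{Outline of the Paper}

Section \ref{sec:back} recalls the results we use and fixes notation. The two steps are carried out in Sections \ref{sec:est} and \ref{sec:local}, which are independent of each other. We combine them in Section \ref{sec:proofs}, which ends with some examples.

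\section{Background and Notation}\label{sec:back}

The letters $c$ and $C$ denote positive constants which may change from line to line. Zeros and poles are counted with multiplicity. We need one fact about $G$-functions.

\begin{theorem}[Andr\'e, Chudnovsky--Chudnovsky, Katz; see {\cite[\S3]{And}}, \cite{DGS}]\label{thm:ACK}
The minimal linear differential equation of a $G$-function has only regular singular points on $\mathbb{P}^1$, and all its exponents are rational.
\end{theorem}

We also use Stahl's description of the cut of minimal capacity.

\begin{theorem}[Stahl \cite{St85,St12}; see also {\cite[\S3]{AY15}}]\label{thm:stahl}
Let $f$ be algebro-logarithmic and not single-valued. There is a compact set $\Delta\subset\C$, a finite union of analytic arcs with their endpoints, such that:
\begin{enumerate}
\item $D=\mathbb{P}^1(\C)\setminus\Delta$ is connected, and $f$ extends to a meromorphic function on $D$;
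\item the continuations of $f$ from the two sides of each arc are different;
\item if $g$ is the Green function of $D$ with pole at infinity, then $(\partial g/\partial z)^2$ is a rational function with at most simple poles.
\end{enumerate}
\end{theorem}

Let $f$ be irrational and algebro-logarithmic. It is not single-valued, since otherwise all its singularities would be poles. Fix $\Delta$ as above and extend $g$ by zero on $\Delta$. We call $f$ \emph{normalized} if it is holomorphic and bounded on $D$ and $f(\infty)=0$. There are polynomials $H\ne0$ and $H_1$ such that $Hf-H_1$ is normalized, with the same $\Delta$. We assume that $f$ is normalized until the end of the proof of Proposition \ref{prop:global}.

\medskip
\noindent\emph{Vertices.} By the normal form of a quadratic differential \cite[\S6]{Str}, each point of $\Delta$ has a local coordinate $\zeta$ in which
\begin{equation}\label{eq:g}
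g=|\im\zeta^{k/2}|,
\end{equation}
where $k\ge1$. Thus $\Delta$ consists locally of the $k$ rays $\arg\zeta=2\pi j/k$. Put $w=\log\zeta$. For $j\in\mathbb{Z}$, let $F_j(w)$ be the continuation of $f$ from the strip $2\pi(j-1)/k<\im w<2\pi j/k$ to a left half-plane. Then, for some $d\geq 1$,
\begin{equation}\label{eq:F}
F_j\in\C\{e^{w/d}\}[w],\qquad F_{j+k}(w)=F_j(w-2\pi i),\qquad F_j\ne F_{j+1}.
\end{equation}
As $\re w\to-\infty$ in a horizontal strip, a nonzero element of this ring is asymptotic to a constant multiple of $e^{aw}w^b$, with $a\in\mathbb{Q}$. In particular, the jump of $f$ has only finitely many zeros on $\Delta$.

Let $V\subset\Delta$ be the finite set consisting of these zeros, the points of $\Sigma\cap\Delta$, and the points where $k\neq2$. We call its elements \emph{vertices}, and the components of $\Delta\setminus V$ \emph{edges}.

\medskip
\noindent\emph{Edges.} Give $\mathbb{P}^1(\C)\setminus V$ a conformal metric equal to $|d\zeta/\zeta|$ near each vertex. Distances and balls refer to this metric. Fix $\varepsilon_0>0$ so small that the $4\varepsilon_0$-neighborhoods $N_e$ of the edges $e$ are disjoint simply connected strips with the following properties.
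\begin{itemize}
\item There is a harmonic function $g_e$ on $N_e$, without critical points, such that $|g_e|=g$.
\item There are bounded holomorphic functions $f_e^\pm$ on $N_e$ with $f=f_e^\pm$ where $\pm g_e>0$.
\item The jump $\rho_e=f_e^+-f_e^-$ has no zeros on the closure of $N_e$ in $\mathbb{P}^1(\C)\setminus V$.
\end{itemize}
By the asymptotics above, $\arg\rho_e$ is bounded on $N_e$, and $|\rho_e|\ge c|\zeta|^C$ near its ends. For a rational function $r$ we put
\begin{equation}\label{eq:u}
u_e=\frac{r-f_e^+}{r-f_e^-},\qquad\text{so that}\qquad r-f_e^+=\frac{\rho_eu_e}{1-u_e},\quad r-f_e^-=\frac{\rho_e}{1-u_e}.
\end{equation}

\section{Estimates Away from the Vertices}\label{sec:est}

Fix an integer $K\ge0$. Let $r=p/q$ be in lowest terms, let $n=\deg q$ be large, and suppose that
\begin{equation}\label{eq:good}
\ord(f-r)\ge2n-K.
\end{equation}
Put $\ell=\log n$. Constants in this section depend only on $f$ and $K$. We make no attempt to optimize the powers of $\ell$.

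\begin{proposition}\label{prop:est}
Let $W$ be the set $\{g\le1\}$ with the disc $n|\zeta|^{k/2}<\ell^{40}$ removed at each vertex. There is a union $\mathcal{E}$ of $O(\ell^{14})$ balls of radius $n^{-10}$ such that on $W\setminus\mathcal{E}$ we have
\begin{align}
\log|u_e|&=-2ng_e+O(\ell^{14})&&\text{within distance $2\varepsilon_0$ of $e$},\label{eq:est1}\\
\log|r-f|&=-2ng+O(\ell^{14})&&\text{where $ng\ge\ell^{15}$}.\label{eq:est2}
\end{align}
Moreover, $r$ has $O(\ell^{50})$ poles in each disc $n|\zeta|^{k/2}\le4\ell^{50}$.
\end{proposition}

We need a Harnack inequality whose constant is polynomial in the length of a cylinder.

\begin{lemma}\label{lem:harnack}
Let $X$ be a connected Riemann surface with a conformal metric which, outside a compact set, is a finite union of flat half-cylinders. Let $X_0$ be obtained by cutting off each end at a length between $10$ and $O(\ell)$. Let $X_1$ be the set of points of $X_0$ at distance at least $3$ from $\partial X_0$.

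Let $v\ge0$ be a bounded Borel function on $X_0$ which, on each ball of radius $\varepsilon_0$ in $X_0$, differs by at most $E$ from a superharmonic function. Then for every ball $B$ of radius $1$ centered in $X_1$,
\[
\int_Bv\le C\ell^2\Bigl(\inf_{X_1}v+E\ell\Bigr).
\]
\end{lemma}

\begin{proof}
The mean value inequality gives $\int_{B(y,\varepsilon_0/2)}v\le C(v(y)+E)$. By a chain of balls, this compares $v$ on any two balls a bounded distance apart. It remains to move along a cylinder.

Let $s$ be the axial coordinate, and let $|s_1-s_2|\geq1$. Take the tent function of height $1$ with apex at $s_1$, one foot at $s_2$, and the other foot at distance $1$ from $s_1$. Smoothing it by a fixed kernel supported in $[-1/3,1/3]$ gives a function $\psi(s)\ge0$ with bounded $C^2$ norm. We have $\psi''\ge0$ for $|s-s_1|\ge1/3$, and $\psi''\ge c/\ell$ for $|s-s_2|\le1/4$.

Write $\psi$ as a sum of $O(\ell)$ nonnegative functions of bounded $C^2$ norm, each supported in a ball of radius $\varepsilon_0$. The hypothesis then gives $\int v\psi''\le CE\ell$. Hence
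\[
\int_{|s-s_2|\le1/4}v\le C\ell\Bigl(\int_{|s-s_1|\le1/3}v+E\ell\Bigr).
\]
To pass between two points of $X_1$ we use this inequality at most twice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:est}]
Scale $p$ and $q$ so that $\max_\Delta\max(|p|,|q|)=1$. Put $R=qf-p$ and $R_e^\pm=qf_e^\pm-p$. Since $\deg p\le n$ and $\ord R\ge n-K$, the maximum principle on $D$ gives
\begin{equation}\label{eq:BW}
|p|,|q|\le e^{ng},\qquad |R|\le Ce^{-(n-K)g}.
\end{equation}

Let $X$ be the connected double cover of $\mathbb{P}^1(\C)\setminus V$ obtained by gluing two copies $D^+,D^-$ of $D$ crosswise along the edges. Let $N_e^\pm$ be the sheet over $N_e$ whose part $\pm g_e>0$ lies in $D^+$. Define
\[
h_1=\begin{cases}\log|R|+(n-K)g&\text{on }D^+,\\ \log|R_e^\pm|\pm(n-K)g_e&\text{on }N_e^\pm,\end{cases}
\qquad h_2=\log|q|-ng\quad\text{on }D^-.
\]
Both functions are subharmonic, and by \eqref{eq:BW} both are at most a constant $C_0$.

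Let $X_0$ be obtained by cutting off the ends at $n|\zeta|^{k/2}=\ell^{30}$. At a point of $X_0\cap D^-\cap N_e^\pm$ at distance at least $\varepsilon_0$ from $e$, we have
\[
R_e^\pm=\pm q\rho_e+R,\qquad n^{-C}\le|\rho_e|\le C,\qquad ng\ge c\ell^{30}.
\]
By \eqref{eq:BW}, the functions $\max(h_1,-\ell^{20})$ and $\max(h_2,-\ell^{20})$ therefore differ there by $O(\ell)$. Let $h=h_1$ wherever $h_1$ is defined, and $h=h_2$ elsewhere. Then
\[
v=C_0-\max(h,-\ell^{20})
\]
satisfies the hypothesis of Lemma \ref{lem:harnack} with $E=O(\ell)$.

We claim that $\inf_{X_1}v=O(\ell^{11})$. Choose $z_0\in\Delta$ with $\max(|p|,|q|)=1$ at $z_0$. If $z_0$ lies in one of the discs $n|\zeta|^{k/2}<1$, replace it by a point on the boundary of that disc where $\max(|p|,|q|)\ge1$. In either case $ng(z_0)\le1$. Suppose first that $z_0$ lies below $X_1$. Then it lies on an edge $e$. Solving for $p$ and $q$ in terms of $R_e^\pm$, we find that $h_1\ge-C\ell$ at one of the two points above $z_0$.

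Otherwise $z_0$ is near a vertex, and $1\le n|\zeta|^{k/2}\le C\ell^{30}$ at $z_0$. Let $g_j=\pm\im e^{kw/2}$ be the continuation of $g$ from the $j$th strip, and put
\[
v_j=C_0-\log|qF_j-p|-(n-K)g_j.
\]
After enlarging $C_0$, \eqref{eq:BW} shows that $v_j$ is a nonnegative superharmonic function on the union of the $j$th half-strip and its two neighbors. This union is a half-strip of width $6\pi/k$. Solving for $p$ and $q$ as before, we find a $j$ such that $v_j=O(\ell)$ at a point above $z_0$ whose distance from the sides of this half-strip is at least $\pi/k$.

Take a ball of fixed radius on the middle line, corresponding to a ball in $X_1$, whose horizontal distance $s$ from that point satisfies $e^{ks/2}\le C\ell^{30}$. Comparison with the first eigenfunction of the strip shows that its harmonic measure from that point is at least $ce^{-ks/6}\ge c\ell^{-10}$. Thus $v_j=O(\ell^{11})$ somewhere on the ball, which proves the claim.

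By Lemma \ref{lem:harnack}, every ball of radius $\varepsilon_0/10$ centered in $X_1$ contains a point where $v=O(\ell^{13})$, and hence $h\ge-C\ell^{13}$. Over $W$, both $h_1$ and $h_2$ are locally logarithms of moduli of holomorphic functions. Cover $W$ by $O(\ell)$ balls of radius $\varepsilon_0/4$, and apply the Poisson--Jensen formula on the concentric balls of radius $\varepsilon_0$. Each concentric ball of radius $\varepsilon_0/2$ contains $O(\ell^{13})$ zeros of the relevant function. Let $\mathcal{E}$ be the union of the balls of radius $n^{-10}$ about these zeros. Over $W\setminus\mathcal E$ we obtain
\begin{itemize}
\item $h_1=O(\ell^{14})$ on both sheets, within distance $2\varepsilon_0$ of $\Delta$;
\item $h_1=O(\ell^{14})$ on $D^+$ and $h_2=O(\ell^{14})$ on $D^-$, elsewhere.
\end{itemize}
Since $u_e=R_e^+/R_e^-$, the first estimate gives \eqref{eq:est1}, and with \eqref{eq:u} it gives \eqref{eq:est2} near $\Delta$. Since $f-r=R/q$, the second gives \eqref{eq:est2} elsewhere.

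Finally, $\log|q|\le C\ell^{50}$ on twice the disc in the last assertion, and $\log|q|\ge-C\ell^{14}$ at some point of that disc. Jensen's formula bounds the number of zeros of $q$.
\end{proof}

\section{A Local Inequality at a Vertex}\label{sec:local}

Fix $k\ge1$ and elements $F_j\in\C\{x\}[w]$, $j\in\mathbb{Z}$, such that
\[
F_{j+k}(x,w)=F_j(x,w-2\pi i),\qquad F_j\ne F_{j+1}.
\]
Let $L$ be a large real number. We regard the $F_j$ as functions of $t$ through $w=-L+t$ and $x=e^w$. \emph{Translation} means $t\mapsto t+2\pi i$ together with $j\mapsto j+k$. We work in the following \textbf{local setup}:

\begin{center}
\begin{tabular}{p{1.3cm}p{12cm}}
$r$ & a meromorphic function on the disc $|x|<2e^{-L}$.\\
$\tO$ & a domain $\re t<\chi(\im t)$, where $\chi$ is continuous, piecewise analytic and $2\pi$-periodic, with $|\chi|,|\chi'|\le1/2$.\\
$\Omega$ & the corresponding Jordan domain in the $x$-plane, including $x=0$.\\
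$\alpha_j,\beta_j$ & closed arcs which subdivide $\partial\tO$ in the order $\ldots,\alpha_j,\beta_j,\alpha_{j+1},\ldots$, compatibly with translation. They are oriented upwards.\\
$P$ & the number of poles of $r$ in $\Omega$.
\end{tabular}
\end{center}

\begin{proposition}\label{prop:local}
There is a countable subgroup $\Theta\subset\mathbb{R}/2\pi\mathbb{Z}$, depending only on the $F_j$, with the following property. Let $\theta\notin\Theta$ and $A\ge2$. In the local setup, suppose that $P\le L^A$ and that for all $j$:
\begin{enumerate}
\item[(i)] on $\alpha_j$ we have $e^{-L^A}\le|r-F_j|\le e^{-L^2}$ and $|\frac{d}{dt}(r-F_j)|\le e^{-L^2}$;
\item[(ii)] $\beta_j$ lies within $1/L$ of $2\pi ij/k$, and along $\beta_j$ the function $u=(r-F_j)/(r-F_{j+1})$ has argument $\theta$ and monotone modulus.
\end{enumerate}
Then, for $L$ sufficiently large,
\[
I:=-\frac1{2\pi}\sum_{j=1}^k\int_{\alpha_j}d\arg(r-F_j)\le 2P+O(1).
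\]
The lower bound for $L$ and the implied constant depend only on the $F_j$, $\theta$ and $A$.
\end{proposition}

The rest of this section is devoted to the proof. All $o(1)$ terms refer to $L\to\infty$.

\subsection{Classes of Branches}

Let $b_0$ bound the degrees of the $F_j$ in $w$. List the monomials $x^aw^b$ with $a\ge0$ and $0\le b\le b_0$ as $\mathfrak m_0,\mathfrak m_1,\ldots$, by increasing $a$ and then by decreasing $b$. Let $\cR_\nu$ be the space of elements of $\C\{x\}[w]$ involving only $\mathfrak m_\nu,\mathfrak m_{\nu+1},\ldots$. Note that $\partial_w\cR_\nu\subset\cR_{\nu+1}$.

Let $\varsigma$ be a constant of modulus $1$, to be chosen below, and put $\sigma_\nu(x)=\varsigma\,\mathfrak m_\nu(x,-L)$. For $G\in\cR_\nu$, let $[G]_\nu$ be the coefficient of $\mathfrak m_\nu$ in $G$, divided by $\varsigma$. For fixed $G\in\cR_\nu$, $|x|\le Ce^{-L}$ and $|t|\le L$, we have
\begin{equation}\label{eq:lead}
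\frac{G(x,-L+t)}{\sigma_\nu(x)}=[G]_\nu+O\Bigl(\frac{1+|t|}{L}\Bigr),\qquad\Bigl|\frac{\sigma_{\nu+1}}{\sigma_\nu}\Bigr|\le\frac1L.
\end{equation}
The $F_j$ span a finite-dimensional space. Fix $N$ such that this space meets $\cR_N$ only in $0$.

A \emph{class of level} $\nu$, where $0\le\nu\le N$, is an equivalence class of integers for the relation $F_j-F_l\in\cR_\nu$. Its \emph{children} are the classes of level $\nu+1$ contained in it. There is one class of level $0$, and $F_j$ is constant on each class of level $N$. A class $\cC$ of level $\nu$ is \emph{periodic} if $\cC+k=\cC$, or equivalently if $\partial_wF_j\in\cR_\nu$ for $j\in\cC$. A nonperiodic class is disjoint from all its translates, so it is finite. Up to translation there are finitely many classes.

Choose $j_\cC\in\cC$ for each class, compatibly with translation for the nonperiodic ones. Define a function $B_\cC$, a constant $\lambda_\cC$ and a closed set $Z_\cC(T)$ as follows.
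\begin{itemize}
\item If $\cC$ is periodic, then $B_\cC=F_{j_\cC}(x,-L)$, $\lambda_\cC=[\partial_wF_{j_\cC}]_\nu$, and $Z_\cC(T)$ is the closure of $\tO$.
\item Otherwise $B_\cC=F_{j_\cC}$, $\lambda_\cC=0$, and $Z_\cC(T)$ is the part of the closure of $\tO$ where $|t-2\pi ij_\cC/k|\le T$.
\end{itemize}
Put $Y_\cC=(r-B_\cC)/\sigma_\nu$. If $\cC$ is periodic, then $Y_\cC$ is a meromorphic function of $x$, and the children of $\cC$ are periodic exactly when $\lambda_\cC=0$.

For a child $\cD$ of $\cC$, let $\mu_\cD=[F_{j_\cD}-F_{j_\cC}]_\nu$. If $\cD'\subset\cD$ is a class of level greater than $\nu$, then
\begin{equation}\label{eq:center}
\frac{B_{\cD'}-B_\cC}{\sigma_\nu}=\lambda_\cC t+\mu_\cD+o(1)\qquad\text{within distance $1$ of }Z_{\cD'}(L^{1/4}).
\end{equation}
This follows from \eqref{eq:lead}, applied to $F_{j_{\cD'}}-F_{j_\cC}$ and, when $\cC$ is periodic and $\cD'$ is not, also to $\partial_wF_{j_\cC}$. The estimate is uniform because it is invariant under translation. Indeed, $\mu_{\cD+k}=\mu_\cD-2\pi i\lambda_\cC$ for periodic $\cC$.

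For children $\cD\ne\cD'$ of a common class, the differences $\mu_\cD-\mu_{\cD'}$ are nonzero. They lie in finitely many progressions with steps $2\pi i\lambda_\cC$. Choose $\varsigma$ so that none of these differences, and no nonzero step, is real. Then for some fixed $0<\varepsilon<1/20$,
\begin{equation}\label{eq:sep}
|\im(\mu_\cD-\mu_{\cD'})|\ge20\varepsilon\,(1+|\mu_\cD-\mu_{\cD'}|).
\end{equation}
Let $\Theta$ be generated by $\pi$, $2\pi/k$, $\arg\varsigma$, and the arguments of the nonzero coefficients of all the $F_j-F_l$. Below, $M$ is a large constant depending only on the $F_j$ and $\theta$.

For $\cD$ of level $\nu+1$, let
\[
O_\cD=\{t\in Z_\cD(L^{1/4}):|r-B_\cD|\le2\varepsilon|\sigma_\nu|\}.
\]
Applying \eqref{eq:center} and \eqref{eq:sep} to the class of highest level containing two given classes, we see that \emph{the sets $O_\cD$ of a given level are pairwise disjoint}. In particular, if $\cD$ is nonperiodic, then $O_\cD$ is disjoint from its translates.

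We say that $\alpha_l$ and $\beta_l$ are \emph{near} $\cD$ if $|l-j|\le k+1$ for some $j\in\cD$. Up to translation, there are finitely many pairs consisting of a class and an arc near it.

\begin{lemma}\label{lem:chord}
Let $Q$ be a path-connected subset of the closure of $\tO$ which contains $\alpha_j$ for some $j\in\cD$ and is disjoint from $Q+2\pi i$. Then $Q$ meets $\partial\tO$ only in arcs near $\cD$.
\end{lemma}

\begin{proof}
Otherwise $Q$ contains a path joining two boundary points more than a period apart. Its endpoints are interlaced with those of its translate, so the two paths meet.
\end{proof}

\subsection{The Inductive Statement}

Put $T_\nu=4^{N-\nu}L^{1/5}$ and $\varrho=\exp(-L^{1/6})$. By descending induction on $\nu$, we attach to each class $\cC$ of level $\nu$ a function $S_\cC$, a graph $\cG_\cC\subset Z_\cC(T_\nu)$, and a set of \emph{marked points} in $\cG_\cC\cap\tO$. These data will be compatible with translation and have the following properties.
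\begin{enumerate}
\item[(a)] $S_\cC=B_\cC+y_\nu\sigma_\nu$, where $y_N=0$ and, for $\nu<N$, $y_\nu$ is a constant with $|y_\nu/T_{\nu+1}-M|\le1$. The marked points are zeros of $r-S_\cC$.
\item[(b)] $|Y_\cC|\le MT_\nu$ on $\cG_\cC$. Hence $\cG_\cC\subset O_\cC$ if $\nu\ge1$.
\item[(c)] $\cG_\cC\cap\partial\tO=\bigcup_{j\in\cC}\alpha_j$, and every component of $\cG_\cC$ contains one of these arcs. The image of $\cG_\cC$ in $\overline\Omega$ is a finite, piecewise analytic graph.
\end{enumerate}
The images of the graphs of level $\nu$, together with $\partial\Omega$, form a connected plane graph. Let $h_\nu$ be the number of its faces in $\Omega$ which contain a pole of $r$. For $\nu<N$, let $m_\nu$ be the number of marked points of level $\nu$ modulo translation. At level $N$ we take $\cG_\cC=\bigcup_{j\in\cC}\alpha_j$ with no marked points, and we put $m_N=I$. We will arrange that
\begin{equation}\label{eq:ind}
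m_\nu+h_\nu\ge(1-\varrho)m_{\nu+1}+h_{\nu+1}-O(1).
\end{equation}

This implies the proposition. Indeed, let $\cC$ be the class of level $0$. The function $\sigma_0$ is constant, and (i) and (ii) show that $Y_\cC=O(1)$ on $\partial\Omega$. Since $|y_0|\to\infty$, the function $Y_\cC-y_0$ has exactly $P$ zeros in $\Omega$. Thus $m_0\le P$, and clearly $h_0\le P$. So $(1-\varrho)^NI\le2P+O(1)$, and $\varrho P=o(1)$.

The next lemma controls the boundary terms in the induction.

\begin{lemma}\label{lem:bdry}
Let $S=S_\cC$ be as in \textup{(a)}. On every arc near $\cC$ we have $\log|r-S|\ge-CL^A$. The total variation of $\arg(r-S)$ on such an arc is $O(1)$, except on the arcs $\alpha_j$ with $F_j=S$. Moreover, for arcs near $\cC$, we have $|Y_\cC|\ge cL$ on $\alpha_j$ if $j\notin\cC$, and on $\beta_j$ if $j,j+1\notin\cC$.
\end{lemma}

\begin{proof}
By translation we may take $j$ and $t$ bounded. By \eqref{eq:lead}, $F_j-S$ is either zero or of the form $\varkappa x^a(1+o(1))$ with a constant $|\varkappa|\ge c$. Its main term is that of $F_j-F_{j_\cC}$ if $j\notin\cC$, and is $-y_\nu\sigma_\nu$ if $j\in\cC$ and $\nu<N$. In particular, its logarithmic derivative is bounded. With (i), this proves the assertions for $\alpha_j$.

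On $\beta_j$ we have
\[
r-S=\frac{(F_j-S)-u(F_{j+1}-S)}{1-u}.
\]
Here $u$ moves monotonically along the ray of argument $\theta\neq0$, and $|\log|u||=O(L^A)$ by (i). This settles the cases $S=F_j$ and $S=F_{j+1}$.

In the remaining case, put $u_1=u(F_{j+1}-S)/(F_j-S)$. Then $\arg u_1-\theta$ is within $O(1/M)$ of a fixed element of $\Theta$. For large $M$, $\arg u_1$ therefore stays away from $0$. This gives
\[
|r-S|\ge c\min(|F_j-S|,|F_{j+1}-S|).
\]
It also shows that $u_1/(u_1-1)$ is bounded, with imaginary part $O(\min(|u_1|,|u_1|^{-1}))$. Since $d\log u_1=d\log|u|+O(|dt|)$, the total variation of $\arg(1-u_1)$ is bounded. The last assertion follows from the same lower bound with $B_\cC$ in place of $S$.
\end{proof}

\subsection{The Inductive Step}

Assume that the data of level $\nu+1$ have been constructed, and put $T=T_{\nu+1}$. Let $\eta$ be a random complex number whose modulus and argument are independent and uniformly distributed in $[1/2,1]$ and $[0,2\pi]$. We will take $y_\nu=y:=T(M+\eta)$ for a suitable value of $\eta$.

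Let $\cD$ be a child of a class $\cC$ of level $\nu$, and write
\[
Y=Y_\cC,\qquad \gamma=\frac{S_\cD-B_\cC}{\sigma_\nu},\qquad\phi=Y-\gamma=\frac{r-S_\cD}{\sigma_\nu}.
\]
By \eqref{eq:center}, $\gamma=\lambda_\cC t+\mu_\cD+o(1)$ within distance $1$ of $Z_\cD(3T)$. Hence on $Z_\cD(3T)$ we have $\gamma'=O(1)$ and $|\gamma|\le C_1T$, with $C_1$ independent of $M$. By (a) and (b), $\phi=o(1)$ on $\cG_\cD$. When $\cD$ is periodic, these are functions of $x$. In that case we carry out the constructions and counts below in $\Omega$, and then pull back to $\tO$.

\medskip
\noindent\emph{Step 1: Starting points.}
Let $U_\cD$ be the union of those components of $\{|\phi|<\varepsilon|\eta|\}$ in the interior of $Z_\cD(2T)$ which border on an arc $\alpha_j$ with $j\in\cD$. Its closure contains $\cG_\cD$ and lies in $O_\cD$. Its boundary has three parts:
\begin{itemize}
\item a part $\Gamma$ of $\partial\tO$, which lies in arcs near $\cD$ by Lemma \ref{lem:chord};
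\item a part $\Lambda$ of the level curve $|\phi|=\varepsilon|\eta|$, along which $\arg\phi$ increases;
\item if $\cD$ is nonperiodic, a part $\Lambda'$ of the circle of radius $2T$ bounding $Z_\cD(2T)$.
\end{itemize}
We shrink this circle slightly, if necessary, so that it contains no zero of $\phi$. For almost all $\eta$ the level curve meets the other parts transversally. Let $m_\cD$ be the number of marked points of $\cD$. We claim that
\begin{equation}\label{eq:flux}
\int_\Lambda d\arg\phi\ge2\pi(1-\varrho)m_\cD-\int_\Gamma d\arg\phi-O(1).
\end{equation}
For periodic $\cD$, this follows from the argument principle.

For nonperiodic $\cD$, let $\omega$ be the harmonic measure of $\Lambda'$ in $U_\cD$. Extended by zero, it is subharmonic on the disc of radius $2T$. Since $U_\cD$ is disjoint from $U_\cD+2\pi i$, it occupies at most two thirds of any disc of radius $100$. Repeated use of the mean value inequality gives $\omega\le Ce^{-cT}$ on the concentric disc of radius $3T/2$. Hence the Riesz mass of $\omega$ on the disc of radius $T$ is $O(e^{-cT})$, and in particular $\int_\Gamma|\partial_n\omega|=O(e^{-cT})$.

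Apply Green's formula to $1-\omega$ and $v=\log(\varepsilon|\eta|/|\phi|)\geq0$. With $\partial_n$ the outward normal derivative, we get
\[
2\pi\sum_{t\in U_\cD,\ \phi(t)=0}(1-\omega(t))=\int_{\partial U_\cD}(1-\omega)\,d\arg\phi-\int_{\partial U_\cD}v\,\partial_n\omega\,|dt|.
\]
On $\Lambda'$ we have $\omega=1$ and $\partial_n\omega\ge0$. On $\Lambda$ we have $v=0$. On $\Gamma$ we have $\omega=0$, and $v=O(L^A)$ by Lemma \ref{lem:bdry}. Since $\omega\le\varrho$ at the marked points, \eqref{eq:flux} follows.

Call a point of $\Lambda$ at which $\phi=\varepsilon\eta$ a \emph{starting point}. Averaged over $\arg\eta$, their number is $\frac1{2\pi}\int_\Lambda d\arg\phi$. By Lemma \ref{lem:bdry}, the integrals over $\Gamma$ are $O(1)$ when $\nu+1<N$. When $\nu+1=N$, their sum over all classes modulo translation is $-2\pi I+O(1)$. In both cases, the expected total number of starting points, modulo translation, is at least $(1-\varrho)m_{\nu+1}-O(1)$.

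\medskip
\noindent\emph{Step 2: Paths.}
From each starting point we follow the solution $t(s)$ of
\begin{equation}\label{eq:path}
Y(t)=(1-s)(\gamma(t)+\varepsilon\eta)+sy,\qquad0\le s\le1.
\end{equation}
This equation can be written as $\Phi_s(t)=\eta$, where
\[
\Phi_s=\frac{Y-(1-s)\gamma-sMT}{a(s)},\qquad a(s)=(1-s)\varepsilon+sT.
\]
The critical points of the nonconstant $\Phi_s$ form a real analytic set of dimension at most one in $(t,s)$. So almost every $\eta$ is a regular value of all the $\Phi_s$. For such $\eta$, the solution continues up to $s=1$ unless it reaches the boundary of $Z_\cD(3T)$. In that case we stop it and call the path \emph{lost}. For periodic $\cD$ and almost all $\eta$, the paths avoid $x=0$.

For $t\in Z_\cD(3T)$, let $\mathcal F_\cD(t)$ be the convex hull of $y$ and the disc of radius $2\varepsilon$ about $\lambda_\cC t+\mu_\cD$. Then $Y(t)\in\mathcal F_\cD(t)$ on the closure of $U_\cD$ and on the paths of $\cD$.

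Suppose that $t$ also lies in $Z_{\cD'}(3T)$ for another child $\cD'$ of $\cC$, and let $\xi,\xi'$ be points of the two discs. By \eqref{eq:sep}, $|\im(\xi'-\xi)|\ge10\varepsilon|\xi'-\xi|$, whereas $\arg(y-\xi)=O(1/M)$. For large $M$, it follows that
\begin{equation}\label{eq:order}
\im\frac{\xi'-\xi}{y-\xi}\quad\text{is nonzero and has the sign of}\quad\im(\mu_{\cD'}-\mu_\cD).
\end{equation}
Thus $\mathcal F_\cD(t)\cap\mathcal F_{\cD'}(t)=\{y\}$. Consequently, a path of $\cD$ avoids the closure of $U_{\cD'}$, and it can meet a path of $\cD'$ only at a common endpoint with $s=1$.

Two paths of the same child are disjoint, since $t$ determines $s$ in \eqref{eq:path}. Paths belonging to different classes $\cC$ are also disjoint, since they lie in the corresponding sets $O_\cC$.

\medskip
\noindent\emph{Step 3: The expected number of lost paths is $O(1)$.}
Where $|\Phi_s|\le1$ on $Z_\cD(3T)$, we have
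\begin{equation}\label{eq:ds}
|\partial_s\Phi_s|\le CT/a(s).
\end{equation}

We first consider paths which reach $\partial\tO$. By Step 2 and Lemma \ref{lem:chord}, they do so on an arc near $\cD$. On such an arc $\gamma=O(1)$, so the condition $|\Phi_s|\le1$ implies
\begin{equation}\label{eq:cone}
Y=sT(M+\Phi_s)+O(1).
\end{equation}
We claim that this forces $s=O(1/T)$, and confines $t$ to a part of the arc on which $\int|dY|=O(1)$.

The arcs on which $|Y|\ge cL$ by Lemma \ref{lem:bdry} are excluded by \eqref{eq:cone}. Put $Y_j=(F_j-B_\cC)/\sigma_\nu$. If $j\in\cC$, then $Y_j$ and its derivative are bounded on the arcs in question, and the claim for $\alpha_j$ follows from (i). On $\beta_j$ we have
\[
Y=Y_j+\frac{u}{1-u}(Y_j-Y_{j+1}),
\]
which proves the claim if $j,j+1\in\cC$.

Suppose that $j\in\cC$ and $j+1\notin\cC$. Then $J=Y_j-Y_{j+1}$ has modulus at least $cL$ and bounded logarithmic derivative, and its argument tends to an element of $\Theta$. So \eqref{eq:cone} forces $u=o(1)$. It follows that $\arg(Y-Y_j)=\theta+\arg J+o(1)$ stays away from $0$. For large $M$, this is compatible with \eqref{eq:cone} only if $sT$ and $uJ$ are bounded. The claim follows because $|u|$ is monotone. The remaining case is symmetric, with $1/u$ in place of $u$.

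By the area formula for $(t,s)\mapsto\Phi_s(t)$, the expected number of paths reaching $\partial\tO$ is at most
\[
C\iint_{|\Phi_s|\le1}|\Phi_s'|\,|\partial_s\Phi_s|\,|dt|\,ds,
\]
where $t$ runs over the arcs near $\cD$. This is $O(1)$ by the claim and \eqref{eq:ds}.

Next let $\cD$ be nonperiodic, and consider paths which reach the circle of radius $3T$. The set $A_s=\{t\in Z_\cD(3T):|\Phi_s(t)|\le1\}$ satisfies
\begin{equation}\label{eq:area}
\operatorname{area}(A_s)\le CTa(s).
\end{equation}
Indeed, its image modulo $2\pi i$ has area $O(T)$. If $\cC$ is nonperiodic, then $A_s\subset O_\cC$ maps injectively to this image. If $\cC$ is periodic, then $Y$ is periodic and $\lambda_\cC\ne0$. In that case, if $t$ and $t+2\pi il$ both lie in $A_s$ and $s\le1/2$, then $l=O(a(s))$. For $s\ge1/2$, \eqref{eq:area} is trivial.

Along a path, $|t'(s)|=|\partial_s\Phi_s|/|\Phi_s'|$. The change of variables $\eta=\Phi_s(t)$, together with \eqref{eq:ds} and \eqref{eq:area}, gives
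\[
\mathbb{E}\sum_{\text{paths}}|t'(s)|^2\le C\int_{A_s}|\partial_s\Phi_s|^2\le\frac{CT^3}{a(s)}\le\frac{CT^2}{s}.
\]
A path reaching the circle has length at least $T$. By the Cauchy--Schwarz inequality, it satisfies $T^2\le2\int s^{1/2}|t'(s)|^2\,ds$. The expected number of such paths is therefore at most $C\int_0^1s^{-1/2}\,ds=O(1)$.

\medskip
\noindent\emph{Step 4: The new graph.}
By Steps 1 and 3, we can fix $\eta$, outside the null sets excluded above, such that the number $\mathsf p$ of paths modulo translation which are not lost satisfies
\begin{equation}\label{eq:p}
\mathsf p\ge(1-\varrho)m_{\nu+1}-O(1).
\end{equation}
First enlarge each $\cG_\cD$ by arcs in $U_\cD$ joining it to the starting points of these paths. This does not decrease the number of faces containing a pole. Then, for each of these paths, add as a \emph{new edge} its final portion after its last point on the enlarged graph. Let $\cG_\cC$ be the union of the resulting graphs over the children of $\cC$, and mark the endpoints of the paths. Properties (a)--(c) hold by construction.

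In $\overline\Omega$ we have added $\mathsf p$ new edges and $m_\nu$ new vertices to a connected plane graph. By Euler's formula, the number of faces has increased by $\mathsf p-m_\nu$. We claim that every face bordering on a new edge contains a pole of $r$, with at most $k+1$ exceptions. The other faces were not changed by the new edges, so the claim gives
\[
h_\nu\ge h_{\nu+1}+\mathsf p-m_\nu-(k+1).
\]
With \eqref{eq:p}, this is \eqref{eq:ind}.

The exceptions are the face containing $x=0$ and the faces bordering on $\beta_1,\ldots,\beta_k$. Any other face is simply connected and lifts to a bounded domain $Q\subset\tO$, whose boundary is a closed walk in a single $\cG_\cC$. Suppose that $Q$ borders on a new edge and contains no pole of $r$. Then $Y=Y_\cC$ is holomorphic on $\overline Q$. We have $\re(Y-y)\le0$ on $\cG_\cC$, and hence on $Q$ by the maximum principle.

At a marked point, $Y$ is conformal and takes the value $y$. The edges arriving there belong to distinct children, and $Y$ maps their directions into a narrow sector about the negative real direction. Since $\re(Y-y)\le0$ on $Q$, a corner of $Q$ at such a point must be the small angle between two of these edges.

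Traverse $\partial Q$ with $Q$ on the left. By \eqref{eq:order}, at every marked corner we pass from a child $\cD$ to a child $\cD'$ with $\im\mu_{\cD'}>\im\mu_\cD$. Between marked corners the child does not change, by the disjointness established in Step 2. The walk is closed and has at least one marked corner, so this is impossible. This proves the claim and completes the proof of Proposition \ref{prop:local}. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:poles}}\label{sec:proofs}

\subsection{The Global Inequality}

Both theorems follow from one inequality.

\begin{proposition}\label{prop:global}
Let $f$ be normalized, and let $r$ satisfy \eqref{eq:good} with $n$ sufficiently large. Let $Z'$ and $P'$ be the numbers of zeros and poles of $r-f$ in $\{z\in\C:ng(z)>\ell^{51}\}$. Then
\[
\ord(f-r)+Z'+P'\le2n+C(f,K).
\]
\end{proposition}

\begin{proof}
We cover $\Delta$ by small domains around the vertices and thin strips along the edges.

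\medskip
\noindent\emph{The vertices.}
Let $a$ be a vertex, with $\zeta$, $k$, $d$ and $F_j$ as in \eqref{eq:g} and \eqref{eq:F}. After the substitution $\zeta=x^d$, the $F_j$ satisfy the assumptions of Section \ref{sec:local} with $kd$ in place of $k$. Fix an angle $\theta$ outside the corresponding group $\Theta$.

Since $\mathcal E$ consists of $O(\ell^{14})$ tiny balls, we can choose $\delta$ with $\ell^{50}\le n\delta^{k/2}\le2\ell^{50}$ such that the circle $|\zeta|=\delta$ is at distance at least $\ell^{-15}$ from $\mathcal E$. Let
\[
w_j=\log\delta+2\pi ij/k,\qquad u=\frac{r-F_j}{r-F_{j+1}}.
\]
By \eqref{eq:est1}, on the disc $|w-w_j|<\ell^{-15}$ the function $\log|u|$ equals $\pm2n\im e^{kw/2}$ plus a harmonic function of size $O(\ell^{14})$. On the disc of half that radius, the gradient of this error is $O(\ell^{29})$. So on the smaller disc,
\[
\frac{d\log u}{dw}=\pm ikn\delta^{k/2}(1+o(1)).
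\]
Hence there is an analytic arc $\beta_j$ on which $\arg u=\theta$ and $\log|u|$ increases from $-\ell^{20}$ to $\ell^{20}$. It lies within $O(\ell^{-30})$ of $w_j$, and its direction is vertical up to $o(1)$. At its endpoints, $ng=\ell^{20}/2+O(\ell^{14})$.

Choose these arcs periodically, and let $\alpha_j$ be the segment in the $w$-plane from the end of $\beta_{j-1}$ to the beginning of $\beta_j$. Together the arcs bound a Jordan domain $\Omega_a$ containing $a$. By \eqref{eq:est2},
\[
-C\ell^{50}\le\log|r-f|\le-c\ell^{20}
\]
within distance $\ell^{-40}$ of each $\alpha_j$.

Now pull back by $\zeta=x^d$, and put $L=-(\log\delta)/d$, which is comparable to $\ell$. The hypotheses of Proposition \ref{prop:local} hold with $A=51$. Here we use Cauchy's estimate for the derivative in (i), and Proposition \ref{prop:est} for the number of poles. The pullback multiplies both $I$ and $P$ by $d$. Writing $P(\cdot)$ for the number of poles of $r$ in a set, we obtain
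\begin{equation}\label{eq:vertex}
-\frac1{2\pi}\sum_{j=1}^k\int_{\alpha_j}d\arg(r-f)\le2P(\Omega_a)+O(1).
\end{equation}

\noindent\emph{The edges.}
Each edge $e$ crosses one of the arcs $\beta_j$ near each of its ends. Join the endpoints of these two arcs by simple paths $s_e^+$ and $s_e^-$ in the bands $\ell^{20}/4<\pm ng_e<\ell^{20}$, outside the domains $\Omega_a$. We can avoid $\mathcal E$ in doing so, because the sum of the diameters of its balls is much smaller than the width of the bands. The two arcs and the two paths bound a Jordan domain $\Omega_e\subset N_e$. We orient them as its boundary.

Apply the argument principle to $r-f_e^+$ on $\Omega_e$. Recall that $\arg\rho_e$ is bounded on $N_e$. On the two arcs, $\arg u_e$ is a nonzero constant. On $s_e^-$, we have $|u_e|>2$ by \eqref{eq:est1}. By \eqref{eq:u}, the change of $\arg(r-f_e^+)$ along each of these three sides is therefore $O(1)$. Hence
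\[
-\frac1{2\pi}\int_{s_e^+}d\arg(r-f)\le P(\Omega_e)+O(1).
\]
The same argument applies to $r-f_e^-$, and so
\begin{equation}\label{eq:edge}
-\frac1{2\pi}\int_{s_e^+\cup s_e^-}d\arg(r-f)\le2P(\Omega_e)+O(1).
\end{equation}

\noindent\emph{Conclusion.}
Let $D_n\subset D$ be the complement of the closures of all the $\Omega_a$ and $\Omega_e$. It contains $\{ng>\ell^{51}\}$, and its boundary consists of the $\alpha_j$ and the $s_e^\pm$ with reversed orientation. Let $Z$ be the number of zeros of $r-f$ in $D_n\setminus\{\infty\}$. Since $r$ has $n$ poles in all, the argument principle on $D_n$, together with \eqref{eq:vertex} and \eqref{eq:edge}, gives
\[
\ord(f-r)+Z-P(D_n)\le2\bigl(n-P(D_n)\bigr)+O(1).
\]
As $Z'\le Z$ and $P'\le P(D_n)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:poles}]
Choose polynomials $H$ and $H_1$ such that $\tilde f=Hf-H_1$ is normalized, and let $K=\deg H$. Let $r$ be a convergent of $f$ whose denominator has large degree $n$. The denominator of $\tilde r=Hr-H_1$ has degree between $n-K$ and $n$, and $\tilde f-\tilde r=H(f-r)$. Thus Proposition \ref{prop:global} applies to $\tilde f$ and $\tilde r$.

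It gives $\ord(f-r)\le2n+C$. After enlarging $C$ to cover the finitely many remaining convergents, we obtain \eqref{eq:main}. Since $\ord(f-r)>2n$, it also gives $Z'+P'=O(1)$, which proves Theorem \ref{thm:poles}. Finally, a formal Laurent solution of a Fuchsian equation converges, and it is algebro-logarithmic if the exponents are rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:G}]
The first assertion follows from Theorems \ref{thm:main} and \ref{thm:ACK}. For the second, the $n$th Hankel determinant is nonzero exactly when $n$ is the degree of the denominator of a convergent \cite[Ch.~2]{NS}. The gaps between these degrees are the degrees of the partial quotients.
\end{proof}

\subsection{Examples and Comments}

We first note that the constant in Theorem \ref{thm:main} must depend on $f$.

\begin{example}
The partial quotients of $f(z^m)$ are the polynomials $a_j(z^m)$. For $j\ge1$, they all have degree at least $m$.
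\end{example}

Next, finiteness of the singular set is not enough without a condition on the singularities.

\begin{example}
The series $f=\sum_{j\ge1}z^{-j!}/(j!)!$ is holomorphic outside $z=0$. Its $j$th partial sum has denominator of degree $j!$ and agrees with $f$ to order $(j+1)!$. Thus even the conclusion of Theorem \ref{thm:CCO} fails for $f$.
\end{example}

Finally, we give a Fuchsian case of Conjecture \ref{conj} which our argument does not reach.

\begin{example}\label{ex:osc}
The series
\[
f(z)=\sum_{j\ge1}\frac{z^{-j}}{j^2+1}=-\int_0^1\frac{\sin(\log x)}{z-x}\,dx
\]
satisfies a Fuchsian equation whose exponents at $z=0$ include $\pm i$. Its jump across $[0,1]$ has infinitely many zeros. We treat each zero of the jump as a vertex, and each vertex contributes $O(1)$ in \eqref{eq:vertex}, so the proof gives no uniform bound in this case.
\end{example}

\end{document}
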